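\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcounter{zlist}
\newenvironment{zlist}{\begin{list}{{\rm(\arabic{zlist})}}{
\usecounter{zlist}\leftmargin2.5em\labelwidth2em\labelsep0.5em
\topsep0.6ex\itemsep0.3ex}}{\end{list}}
\newcounter{blist}
\newenvironment{blist}{\begin{list}{{\rm(\alph{blist})}}{
\usecounter{blist}\leftmargin2.5em\labelwidth2em\labelsep0.5em
\topsep0.6ex\itemsep0.3ex}}{\end{list}}
\newcounter{rlist}
\newenvironment{rlist}{\begin{list}{{\rm(\roman{rlist})}}{
\usecounter{rlist}\leftmargin2.5em\labelwidth2em\labelsep0.5em
\topsep0.6ex\itemsep0.3ex}}{\end{list}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thm}[theorem]{}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
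\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\FP}{\mathrm{FPdim}}
\newcommand{\tom}{\tilde{\omega}}

\begin{document}

\title{Hopf monads and congruence subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A modular category, semisimple or not, carries a canonical Hopf monad. Its Fourier transform and the ribbon twist define a projective representation of $\SL_2(\ZZ)$ on the space of class functions. We prove the congruence subgroup theorem for this representation without assuming semisimplicity: on the span of the characters of projective objects, its projective kernel is a congruence subgroup whose level is the order $N$ of the semisimple part of the twist.

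More generally, the representation generated by all characters, taken modulo its largest subrepresentation of nilpotent elements, is a sum of tensor products $W_d\ot\Sym^d(\CC^2)$ in which $W_d$ factors through $\SL_2(\ZZ/N)$. A term with $d>0$ occurs precisely when the category is not semisimple.

Two further results follow. The twist of a non-semisimple modular category is never diagonalisable. Frobenius-Perron dimensions in an arbitrary finite tensor category over $\CC$ are cyclotomic integers.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Mesablishvili and Wisbauer \cite{MW} showed that bialgebras, antipodes and the Fundamental Theorem of Hopf modules make sense for endofunctors of any category. Their aim was to make the main results on Hopf algebras available outside vector spaces. A basic example of their Hopf monads with a local prebraiding is the functor $\LL\ot-$, for a Hopf algebra $\LL$ in a braided category \cite[Section 6]{MW}. Every finite braided tensor category contains a canonical such $\LL$, its coend. The Fundamental Theorem provides $\LL$ with an integral \cite{BKLT}. For a modular category, the integral leads to a Fourier transform and to a projective representation $\rho$ of $\SL_2(\ZZ)$ on $V=\Hom(\one,\LL)$, found by Lyubashenko and Majid \cite{LM,Ly1}.

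The structural part of Hopf algebra theory thus holds in great generality. Its arithmetic part has mostly been confined to the semisimple case. There the entries of the Fourier matrix are cyclotomic (de Boer and Goeree \cite{dBG}, Coste and Gannon \cite{CG}), and so are the Frobenius-Perron dimensions in any fusion category (Etingof, Nikshych and Ostrik \cite{ENO}). Above all, the projective kernel of $\rho$ is a congruence subgroup. This was proved by Sommerh\"auser and Zhu \cite{SZ} for semisimple factorisable Hopf algebras and by Ng and Schauenburg \cite{NS} for semisimple modular categories.

Without semisimplicity the last statement is false for $V$ itself. For the small quantum group of $\mathfrak{sl}_2$, Kerler \cite{Ke} found that $V$ is the sum of two pieces: a representation with finite image, and the tensor product of another such representation with $\CC^2$. The first piece is the {\em Higman ideal} $\cH$, spanned by the characters of projective objects. It is always a subrepresentation. This is due to Lachowska \cite{La} for small quantum groups, to Cohen and Westreich \cite{CW} for Hopf algebras, and to Gainutdinov and Runkel \cite{GR} in general. Chang, Kolt, Wang and Zhang \cite{CKWZ} proposed $\cH$ as the modular data of a non-semisimple category and examined the validity of the congruence theorem for it in families of examples. To our knowledge it was not known in general that the image of $\SL_2(\ZZ)$ in $\mathrm{PGL}(\cH)$ is even finite.

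We prove that the congruence theorem holds on $\cH$ for every modular category over $\CC$. The level is exactly the least common multiple $N$ of the orders of the twists of the simple objects (see \ref{congruence}). In the semisimple case $\cH=V$, and this is the theorem of Ng and Schauenburg on the projective kernel.

Kerler's decomposition also has a general form. Let $\cU\subseteq V$ be the subrepresentation generated by all characters, and let $\cN$ be its largest subrepresentation consisting of nilpotent elements. We show in \ref{weights} that
$$\cU/\cN\;\simeq\;\bigoplus_{d\geq0}W_d\ot\Sym^d(\CC^2),$$
where the $W_d$ are projective representations of $\SL_2(\ZZ/N)$. We do not prove such a decomposition for the whole of $V$, which may be larger than $\cU$.

Section 6 contains two applications. First, a modular category is semisimple if and only if its twist is diagonalisable (see \ref{log}). This is the analogue for modular categories of a question of Etingof and Gelaki \cite{EG} on Hopf algebras of finite exponent. It shows that a self-dual $C_2$-cofinite vertex operator algebra with rigid module category is either rational or has a logarithmic module (see \ref{voa}). Second, Frobenius-Perron dimensions are cyclotomic integers in every finite tensor category over $\CC$ (see \ref{FP}).

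The proofs use the operators on $V$ attached to simple closed curves on the torus (Section 3). As in the formula of Rosso and Jones \cite{RJ}, their matrix entries on characters are traces of rotations of tensor powers. The idea of letting the Galois group act on such traces is that of \cite{SZ} and \cite{NS}. Related traces for non-semisimple Hopf algebras were introduced by Kashina, Montgomery and Ng \cite{KMN}, who showed that they are linearly recursive, and were studied further by Shimizu \cite{Sh4}.

Two steps are new. The traces are no longer periodic in the curve, but we show in Section 4 that they are polynomial on residue classes modulo $N$. Moreover, the curve operators no longer determine $\rho$ through the Verlinde formula. We replace that formula by the observation that suitable elements of $\cH$ give curve operators of rank one (see \ref{rankone}). The congruence modulo primes used in \ref{log} is modelled on the proof of Cauchy's theorem by Kashina, Sommerh\"auser and Zhu \cite{KSZ}. Other recent progress on the arithmetic of non-semisimple Hopf algebras includes the classification in dimension $pq$ by Zhen, Liu and Yu \cite{ZLY}.

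\section{The Hopf monad of a modular category}

We work over $\CC$ and follow the terminology of \cite{EGNO}. Throughout, $\zeta_n=e^{2\pi i/n}$. This section collects known facts and fixes notation.

\begin{thm}\label{modular}{\bf Modular categories.} \em
A {\em modular category} is a finite ribbon tensor category $\cC$ whose M\"uger centre is trivial. It need not be semisimple. See \cite{Sh2} for the equivalent forms of the non-degeneracy condition. We fix such a category, with twist $\theta$ and Grothendieck ring $\Gr(\cC)$. The letter $L$ always denotes a simple object, and $P_L$ is its projective cover.

Let $A=\End(\id_\cC)$. This is a finite dimensional commutative algebra. An element $z\in A$ acts on $L$ by a scalar $\omega_L(z)$. If all these scalars vanish, then $z$ is nilpotent. Hence the $\omega_L$ exhaust the set $\Omega$ of characters of $A$. Since $P_L$ is indecomposable, $\omega_L(z)$ is the only eigenvalue of $z$ on $P_L$. In particular, all composition factors $L'$ of $P_L$ satisfy $\omega_{L'}=\omega_L$.

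By a theorem of Etingof \cite{Et}, the numbers $\theta_L=\omega_L(\theta)$ are roots of unity. We let $N$ be the least common multiple of their orders. Thus $\theta^N\in A$ is unipotent.
\end{thm}

\begin{thm}\label{coend}{\bf The coend and the modular group.} \em
The coend $\LL=\int^X X^*\ot X$, with structure maps $\iota_X:X^*\ot X\to\LL$, is a Hopf algebra in $\cC$. So $\LL\ot-$ is a Hopf monad on $\cC$. The product of $\LL$ makes
$$V=\Hom(\one,\LL)$$
an algebra, whose unit we denote by $e$. An element $z\in A$ defines the endomorphism of $\LL$ which sends $\iota_X$ to $\iota_X\circ(\id\ot z_X)$. This gives an action of $A$ on $V$, written $z\cdot u$. We use the following results \cite{Ly1,Ly2,Sh2}; see also \cite{GR}.
\begin{zlist}
\item The {\em Drinfeld map} $D:V\to A$ is an isomorphism of algebras. Here $D(u)_Y$ is obtained by encircling a strand coloured by $Y$ with a meridian coloured by $u$.
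\item $V$ is a free $A$-module of rank one, generated by the integral $\Lambda:\one\to\LL$.
\item The operators
$$S(u)=D(u)\cdot\Lambda,\qquad T(u)=\theta\cdot u$$
generate a projective representation $\rho$ of the mapping class group $G=\SL_2(\ZZ)$ of the torus.
\end{zlist}
Here the torus bounds a solid torus with longitude $\lambda$ and meridian $\mu$. We write $(m,l)$ for the homology class $m\lambda+l\mu$. The meridian is oriented so that the full twist of the solid torus realised by $\theta$ sends $\lambda$ to $\lambda+\mu$, and the same orientation is used in (1). Then $S$ and $T$ represent
$$s(m,l)=(-l,m),\qquad t(m,l)=(m,l+m).$$
We also put $t'=st^{-1}s^{-1}$, so that $t'(m,l)=(m+l,l)$. The symbol $\rho(g)$ stands for any lift of the image of $g$ to $\mathrm{GL}(V)$.

By (1) and (3),
\begin{equation}\label{Fourier}
S(uv)=D(u)\cdot S(v)\qquad\text{for } u,v\in V.
\end{equation}
The characters of the algebra $V$ are the maps $\tom=\omega\circ D$ with $\omega\in\Omega$.
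\end{thm}

\begin{thm}\label{characters}{\bf Characters.} \em
For $f\in\End(W)$ put
$$\ch(W,f)=\iota_W\circ(\id\ot f)\circ\mathrm{coev}\in V,\qquad \ch_W=\ch(W,\id),$$
where $\mathrm{coev}:\one\to W^*\ot W$ is the coevaluation. The map $[W]\mapsto\ch_W$ is an injective algebra map $\Gr(\cC)\ot\CC\to V$ (see \cite{Sh1}). Its image $\cR$ has the basis $\{\ch_L\}$, and
\begin{equation}\label{diagonal}
z\cdot\ch_L=\omega_L(z)\,\ch_L\qquad\text{for } z\in A.
\end{equation}
Note that $e=\ch_\one$ and $\tom_\one(\ch_W)=\dim W$, the categorical dimension.
\end{thm}

\begin{lemma}\label{trace}
For every $f\in\End(W)$,
$$\ch(W,f)=\sum_L\Tr\big(f\,|\,\Hom(P_L,W)\big)\,\ch_L .$$
\end{lemma}

\begin{proof}
Let $W'\subseteq W$ be stable under $f$, with quotient $W''$. The map $(\id\ot f)\circ\mathrm{coev}$ factors through the subobject $W''^*\ot W+W^*\ot W'$ of $W^*\ot W$. By dinaturality, the restriction of $\iota_W$ to this subobject factors through its quotient $(W''^*\ot W'')\oplus(W'^*\ot W')$, on which it is $(\iota_{W''},\iota_{W'})$. So the left side is additive in $(W,f)$. The right side is additive as well. Using the socle filtration we may assume that $W$ is a direct sum of copies of one simple object. Then $f$ is a matrix, and the formula follows from dinaturality.
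\end{proof}

\begin{thm}\label{Higman}{\bf The Higman ideal.} \em
Let $\cH\subseteq\cR$ be the span of the $\ch_P$ with $P$ projective. It is an ideal of $\cR$, and it is stable under $\rho$ by \cite{GR}. For $\omega\in\Omega$ put
$$\cH_\omega=\mathrm{span}\{\ch_{P_L}\mid\omega_L=\omega\}\neq0,\qquad \cH^\omega=S^{-1}\cH_\omega .$$
By \ref{modular} and (\ref{diagonal}), $A$ acts on $\cH_\omega$ through $\omega$. Hence
$$\cH=\bigoplus_{\omega\in\Omega}\cH_\omega=\bigoplus_{\omega\in\Omega}\cH^\omega,$$
and (\ref{Fourier}) gives
\begin{equation}\label{eigen}
ux=\tom(u)\,x\qquad\text{for } u\in V,\ x\in\cH^\omega .
\end{equation}
Furthermore, $T^N$ is the identity on $\cH$. So $\rho(t^N)$ and $\rho(t'^N)$ act on $\cH$ by scalars.
\end{thm}

\section{Curve operators}

\begin{thm}\label{links}{\bf Links in the solid torus.} \em
Lyubashenko's construction evaluates framed oriented tangles whose closed components are coloured by elements of $V$ (see \cite{Ly2}, \cite{Vi}, \cite[Section 3]{DGGPR}). The colour $\ch_X$ has the same effect as the object $X$.

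A coloured link $K$ in the solid torus has a value $\langle K\rangle\in V$. It is determined by the rule that $D(\langle K\rangle)_Y$ is the evaluation of $K$ with a strand coloured by $Y$ passing through the hole. We use the following standard properties.
\begin{rlist}
\item The value is unchanged by isotopies and by slides over components coloured by $\Lambda$.
\item A component coloured by $\langle K\rangle$ may be replaced by its satellite with pattern $K$.
\item The core coloured by $u$ has value $u$. Adding a parallel longitude coloured by $x$ gives $xu$, and adding a meridian coloured by $x$ gives $D(x)\cdot u$.
\item The closure of a ribbon braid acting as $f\in\End(W)$ has value $\ch(W,f)$.
\end{rlist}

Let $a\in\ZZ^2$ be a primitive vector. Represent it by a simple closed curve on a torus parallel to the boundary, framed by that torus. For $x,u\in V$, let $x_a(u)$ be the value of this curve coloured by $x$, together with the core coloured by $u$. This defines the {\em curve operator} $x_a\in\End(V)$, which is linear in $x$. We have
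\begin{equation}\label{basic}
x_\lambda(u)=xu,\qquad x_\mu(u)=D(x)\cdot u,\qquad (\ch_X)_{-a}=(\ch_{X^*})_a .
\end{equation}
\end{thm}

\begin{thm}\label{covariance}{\bf Covariance.}
For $g\in G$, $x\in V$ and primitive $a$,
$$x_{ga}=\rho(g)\,x_a\,\rho(g)^{-1}.$$
\end{thm}

\begin{proof}
It suffices to treat $t$ and $s$. By (ii), a full twist of the solid torus applies $T$ to the value of any link. It moves $a$ to $ta$, and it changes the framing of the core by one, which replaces $u$ by $Tu$. Thus $Tx_a(u)=x_{ta}(Tu)$.

By (iii), $Sv$ is the value of the core coloured by $\Lambda$ with a meridian $\mu_0$ coloured by $v$. By (ii), $Sx_a(u)$ is obtained by colouring $\mu_0$ with $u$ and placing the curve $a$, coloured by $x$, on the boundary of a tubular neighbourhood of $\mu_0$.

Surgery on the $0$-framed core turns the solid torus into a solid torus with core $\mu_0$. In the new manifold the curve can therefore be pushed out to the boundary. The longitude of $\mu_0$ is carried to $\mu$, so the curve arrives as $sa$. An isotopy in the new manifold is a sequence of isotopies in the old one and slides over the surgery curve. By (i) and (ii), $Sx_a(u)=x_{sa}(Su)$.
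\end{proof}

\begin{thm}\label{rotation}{\bf Curves as rotations.}
Let $X$ be an object, $Y$ a simple object and $m>0$. There is an automorphism $\beta$ of $W=X^{\ot m}\ot Y$ such that, for all $l$ prime to $m$,
$$(\ch_X)_{(m,l)}(\ch_Y)=\sum_L\Tr\big(\beta^l\,|\,\Hom(P_L,W)\big)\,\ch_L .$$
Every eigenvalue $\xi$ of $\beta$ on $\Hom(P_L,W)$ satisfies $\xi^m=\theta_L/\theta_Y$.
\end{thm}

\begin{proof}
Place $m$ strands coloured by $X$ at equal distances on a circle, with radial framing, and place a strand coloured by $Y$ at the centre. Let $\beta$ be the ribbon braid which turns the circle through the angle $2\pi/m$ and leaves the central strand fixed.

The closure of $\beta^l$ is the curve $(m,l)$ together with the core. The formula therefore follows from \ref{links}(iv) and Lemma \ref{trace}. The braid $\beta^m$, combined with a full twist of the central strand, is the full twist of all strands. Hence $\beta^m=\theta_Y^{-1}\theta_W$. Finally, $\theta_W$ acts on $\Hom(P_L,W)$ as composition with $\theta_{P_L}$, whose only eigenvalue is $\theta_L$.
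\end{proof}

Together with (\ref{diagonal}) and (\ref{basic}), this shows that $x_a(\cR)\subseteq\cR$ for all $x\in\cR$ and all primitive $a$.

\begin{thm}\label{rankone}{\bf Operators of rank one.}
For $x\in\cH^\omega$, $g\in G$ and $u\in V$,
$$x_{g\lambda}(u)=\tom\big(\rho(g)^{-1}u\big)\,\rho(g)x .$$
\end{thm}

\begin{proof}
By \ref{covariance} and (\ref{basic}), $x_{g\lambda}(u)$ is $\rho(g)$ applied to the product of $x$ and $\rho(g)^{-1}u$. Now use (\ref{eigen}).
\end{proof}

\section{Polynomial dependence on the curve}

By a {\em class modulo $n$} we mean the set of all primitive vectors in $\ZZ^2$ which are congruent to a given primitive vector modulo $n$. Each class is Zariski dense in $\CC^2$. The classes modulo $n$ are the orbits of the principal congruence subgroup $\Gamma(n)$.

Fix an object $X$ and simple objects $L$ and $Y$. Let
$$f(m,l)=\text{the coefficient of $\ch_L$ in } (\ch_X)_{(m,l)}(\ch_Y).$$

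Extend $\{\ch_{L'}\}$ to a basis of $V$. The matrices of $S$, of $T$ and of multiplication by the elements $\ch_{L'}$ have entries in a finitely generated field $k\subset\CC$. By \ref{covariance}, all values of $f$ lie in $k$, whatever the choice of $X$, $L$ and $Y$. The algebraic numbers in $k$ form a number field. So there is a multiple $M$ of $N$ such that $\QQ(\zeta_M)$ contains every element of $k$ which lies in a cyclotomic field.

\begin{lemma}\label{galois}
Let $(m,l)$ and $(m,l')$ be primitive, with $m\neq0$ and $l\equiv l'\pmod M$. Then $f(m,l)=f(m,l')$.
\end{lemma}

\begin{proof}
Replacing $X$ by $X^*$ if necessary, we may assume $m>0$. By \ref{rotation},
\begin{equation}\label{powersum}
f(m,l)=\sum_i\xi_i^{\,l},\qquad \xi_i^{\,m}=\theta_L/\theta_Y,
\end{equation}
where the $\xi_i$ do not depend on $l$. They are $mN$-th roots of unity. Hence $f(m,l)\in\QQ(\zeta_M)$.

Adding $m$ to $l$ and $l'$ multiplies both values by $\theta_L/\theta_Y$. Since $l$ is prime to $m$, we may therefore assume that $l$ is prime to $mM$. Then so is $l'$. Choose $b$ with $bl\equiv l'\pmod{mM}$; then $b\equiv1\pmod M$. The automorphism $\zeta_{mM}\mapsto\zeta_{mM}^b$ fixes $f(m,l)$, and by (\ref{powersum}) it sends $f(m,l)$ to $f(m,l')$.
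\end{proof}

\begin{lemma}\label{polyM}
On each class modulo $M^2$, the function $f$ is a polynomial in $m$.
\end{lemma}

\begin{proof}
Let $a=(m,l)$ be primitive with $l\neq0$. The element $t'^M$ has the unipotent lift $ST^{-M}S^{-1}$. By \ref{covariance}, there is thus a polynomial $Q_a$ with
$$Q_a(n)=f(n,l)\qquad\text{for all } n\in m+Ml\,\ZZ .$$
We show that $Q_a=Q_{a'}$ whenever $a'=(m',l')$ is primitive, $l'\ne0$ and $a'\equiv a\pmod{M^2}$.

Adding $M^2l$ to $m$ does not change $Q_a$, and similarly for $a'$. So we may assume $mm'\neq0$. Nor does $Q_a$ change if $l$ is replaced by a non-zero integer $l_1\equiv l\pmod M$ prime to $m$. Indeed, by Lemma \ref{galois}, the two polynomials agree at all non-zero points of $m+Mll_1\ZZ$.

Put $h=\gcd(l,M)=\gcd(l',M)$. This number is prime to $mm'$. By Dirichlet's theorem we may assume that $l=hp$ and $l'=hp'$ for distinct primes $p$ and $p'$ not dividing $mm'$. Since $Mh$ divides $m-m'$, the progressions $m+Mhp\,\ZZ$ and $m'+Mhp'\ZZ$ have infinite intersection. On it $Q_a$ and $Q_{a'}$ agree, again by Lemma \ref{galois}. Hence $Q_a=Q_{a'}$.

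The remaining vectors $(\pm1,0)$ are covered by $f(\pm1,0)=f(\pm1,M^2)$.
\end{proof}

The number $M$ depends on a field of definition. We now remove it.

\begin{thm}\label{poly}{\bf Polynomiality of curve operators.}
Let $x\in\cR$ and let $c$ be a class modulo $N$.
\begin{zlist}
\item There is a polynomial $Q^x_c$ with coefficients in $\End(\cR)$ such that
$$x_{(m,l)}|_\cR=Q^x_c(m)\qquad\text{for all }(m,l)\in c .$$
\item If $x=\ch_X$ for an object $X$, the coefficients of $Q^x_c$ are matrices over $\QQ(\zeta_N)$ in the basis $\{\ch_L\}$.
\end{zlist}
\end{thm}

\begin{proof}
(1) It is enough to consider the functions $f$ above. Let $\cF$ be the span of the $G$-translates of $f$. By \ref{covariance}, every element of $\cF$ has the form $a\mapsto\varphi((\ch_X)_a)$ for a linear form $\varphi$ on $\End(V)$. Hence $\cF$ is finite dimensional, and $t^N$ acts unipotently on it.

By Lemma \ref{polyM}, each element of $\cF$ is given by a unique family of polynomials in two variables, indexed by the classes modulo $M^2$. Two commuting groups act on such families. The finite group $\overline G=\SL_2(\ZZ/M^2)$ permutes the classes, and $\SL_2(\CC)$ acts by linear substitutions. The action of $G$ is the diagonal one.

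The subgroup $\Gamma(M^2)$ acts through $\SL_2(\CC)$ alone and is Zariski dense there. So $\cF$ is stable under $\SL_2(\CC)$, and hence also under $\overline G$. On $\cF$, the element $t^N$ acts as the product of two commuting operators: one of finite order, coming from $\overline G$, and a unipotent one, coming from $\SL_2(\CC)$. The product is unipotent, so the first factor is trivial.

By the theorem of Fricke and Wohlfahrt \cite{Wo}, the conjugates of $t^N$ generate the kernel of $\overline G\to\SL_2(\ZZ/N)$. This kernel therefore acts trivially on $\cF$. It permutes transitively the classes modulo $M^2$ contained in $c$. Thus $f$ is given by the same polynomial in $m$ on all of them.

(2) Let $(m,l)\in c$ with $m>0$. An automorphism of $\QQ(\zeta_{mN})$ over $\QQ(\zeta_N)$ has the form $\zeta_{mN}\mapsto\zeta_{mN}^b$, with $b$ prime to $m$ and $b\equiv1\pmod N$. By (\ref{powersum}) it sends $f(m,l)$ to $f(m,bl)$. By (1) these two numbers are equal. So the polynomial takes values in $\QQ(\zeta_N)$ at infinitely many integers, and its coefficients lie in that field.
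\end{proof}

\section{The congruence theorem}

\begin{thm}\label{congruence}{\bf Congruence subgroup theorem.}
Let $\cC$ be a modular category over $\CC$. The kernel of the projective representation of $\SL_2(\ZZ)$ on the Higman ideal $\cH$ is a congruence subgroup of level $N$. More precisely, $\Gamma(n)$ acts on $\cH$ by scalars if and only if $N$ divides $n$.
\end{thm}

\begin{proof}
The eigenvalues of $T$ on $\cH$ are the numbers $\theta_L$, and $\theta_\one=1$. So $T^n$ is scalar on $\cH$ only if $N$ divides $n$. It remains to show that $\Gamma(N)$ acts by scalars.

Let $c$ be the class of $\lambda=(1,0)$ modulo $N$. For $\omega\in\Omega$ define
$$Q_\omega(m):\cH^\omega\to\cR,\qquad x\mapsto Q^x_c(m)(e).$$
This linear map depends polynomially on $m$. By (\ref{basic}), $Q_\omega(1)$ is the inclusion. By \ref{rankone} and \ref{poly},
\begin{equation}\label{key}
Q_\omega(m)x=\tom\big(\rho(\gamma)^{-1}e\big)\,\rho(\gamma)x
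\qquad\text{for }\gamma\in\Gamma(N),\ \gamma\lambda=(m,l),\ x\in\cH^\omega .
\end{equation}

First take $\gamma=t'^{Nj}t^N$ with $j\in\ZZ$. Then $m=1+N^2j$, and $\rho(\gamma)$ is scalar on $\cH$ by \ref{Higman}. So $Q_\omega(m)$ is a multiple of the inclusion for infinitely many $m$. It follows that
$$Q_\omega(m)x=q_\omega(m)\,x$$
for a scalar polynomial $q_\omega$ which does not depend on $x$. It is non-zero, because $q_\omega(1)=1$.

Now let $\gamma\in\Gamma(N)$ be arbitrary, with $\gamma\lambda=(m,l)$. Multiplying $\gamma$ on the left by powers of $t^N$ and $t'^N$ does not change its image in $\mathrm{PGL}(\cH)$. Using $t^N$ we arrange that $l\neq0$. Using a power of $t'^N$ we then arrange that $m$ is not a root of any of the finitely many $q_\omega$. Now (\ref{key}) shows:
\begin{zlist}
\item $\rho(\gamma)$ acts by a scalar on each $\cH^\omega$.
\end{zlist}
Applying this to $s^{-1}\gamma s\in\Gamma(N)$, we obtain:
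\begin{zlist}
\setcounter{zlist}{1}
\item $\rho(\gamma)$ acts by a scalar $c_\omega$ on each $\cH_\omega=S\cH^\omega$.
\end{zlist}

By (1) and (\ref{eigen}), the restriction of $\rho(\gamma)$ to $\cH$ commutes with multiplication by elements of $V$. Hence, for every $L$,
$$\ch_{L\ot P_\one}=\ch_L\,\ch_{P_\one}$$
is an eigenvector of $\rho(\gamma)$ with eigenvalue $c_{\omega_\one}$. The object $L\ot P_\one$ is projective and has $L$ as a composition factor. So its character has a non-zero component in $\cH_{\omega_L}$. By (2), $c_{\omega_L}=c_{\omega_\one}$. Thus $\rho(\gamma)$ is scalar on $\cH$.
\end{proof}

\begin{corollary}\label{rank}
If $\cC$ has $r$ simple objects, then every prime power $p^n$ dividing $N$ satisfies $p^{n-1}(p-1)\leq4r^2$. In particular, only finitely many roots of unity occur as twists of simple objects in modular categories of a given rank.
\end{corollary}

\begin{proof}
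For $b$ prime to $N$, the elements $t$ and $t^{b^2}$ are conjugate in $\SL_2(\ZZ/N)$. By \ref{congruence}, the operator $T^{b^2}$ on $\cH$ is conjugate to a multiple of $T$. So the set of ratios $\theta_L/\theta_{L'}$ is stable under $\xi\mapsto\xi^{b^2}$. This set has at most $r^2$ elements, and it contains an element of order divisible by $p^n$. Finally, at least a quarter of the units modulo $p^n$ are squares.
\end{proof}

We now turn to the characters of all objects. Put
$$\cU=\sum_{g\in G}\rho(g)\cR,\qquad
\cN=\{u\in\cU\mid \rho(g)u\text{ is nilpotent for all }g\in G\}.$$
If $\cC$ is semisimple, then $\cU=V$ and $\cN=0$.

By \ref{congruence}, each $\gamma\in\Gamma(N)$ has a unique lift $\rho_0(\gamma)\in\mathrm{GL}(V)$ which is the identity on $\cH$. Uniqueness implies that $\rho_0$ is a linear representation of $\Gamma(N)$ and that
\begin{equation}\label{normal}
\rho(g)\rho_0(\gamma)\rho(g)^{-1}=\rho_0(g\gamma g^{-1})\qquad\text{for } g\in G.
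\end{equation}

\begin{thm}\label{weights}{\bf The representation generated by characters.}
The action $\rho_0$ of $\Gamma(N)$ on $\cU/\cN$ is the restriction of an algebraic representation $\pi$ of $\SL_2(\CC)$. There are projective representations $W_d$ of $\SL_2(\ZZ/N)$, almost all zero, such that
$$\cU/\cN\;\simeq\;\bigoplus_{d\geq0}W_d\ot\Sym^d(\CC^2)$$
as projective representations of $\SL_2(\ZZ)$.
\end{thm}

\begin{proof}
An element of $V$ is nilpotent if and only if every $\tom$ vanishes on it. So the dual of $\cU/\cN$ is spanned by the forms $\tom\circ\rho(h)^{-1}$, with $h\in G$ and $\omega\in\Omega$. Also, $\cU$ is spanned by the vectors $\rho(g)y$, with $g\in G$ and $y\in\cR$. Fix $g,h,\omega,y$ and consider the matrix coefficient
$$\phi(\gamma)=\tom\big(\rho(h)^{-1}\rho_0(\gamma)^{-1}\rho(g)y\big),\qquad\gamma\in\Gamma(N).$$

The operator $R=\rho(g)^{-1}\rho_0(\gamma)\rho(h)$ is a lift of $g^{-1}\gamma h$, and $\phi(\gamma)=\tom(R^{-1}y)$. Choose $0\neq x\in\cH^\omega$. Since $\rho(h)x\in\cH$, we have $Rx=\rho(g)^{-1}\rho(h)x$. Now \ref{rankone} gives
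$$x_{g^{-1}\gamma h\lambda}(y)=\phi(\gamma)\,\rho(g)^{-1}\rho(h)x .$$
On the right, $\phi(\gamma)$ multiplies a non-zero vector which does not depend on $\gamma$. On the left, $g^{-1}\gamma h\lambda$ stays in a fixed class modulo $N$. By \ref{poly}, $\phi$ is a polynomial in the entries of $\gamma$.

Thus all matrix coefficients of $\rho_0$ on $\cU/\cN$ are polynomial. As $\Gamma(N)$ is Zariski dense in $\SL_2(\CC)$, the representation extends to an algebraic representation $\pi$. By (\ref{normal}) and density, $\pi(g)^{-1}\rho(g)$ commutes with $\pi(\SL_2(\CC))$ for every $g\in G$. It therefore acts on the multiplicity spaces $W_d$ of $\pi$. This defines projective representations of $G$, in which $\Gamma(N)$ acts by scalars.
\end{proof}

\section{Logarithms and cyclotomic integers}

We first show that the symmetric powers in \ref{weights} detect the failure of semisimplicity.

\begin{thm}\label{log}{\bf Characterising semisimplicity.}
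For a modular category $\cC$ over $\CC$, the following are equivalent:
\begin{blist}
\item $\cC$ is semisimple;
\item the image of $\SL_2(\ZZ)$ in $\mathrm{PGL}(V)$ is finite;
\item the twist $\theta$ is diagonalisable on every object;
\item $W_d=0$ for all $d>0$.
\end{blist}
\end{thm}

\begin{proof}
(a)$\Rightarrow$(b) In this case $V=\cH$, and \ref{congruence} applies.

(b)$\Rightarrow$(c) Some power $T^n$ with $n>0$ is scalar. Since $Te=e$, it is the identity. As $V$ is a faithful $A$-module, $\theta^n=1$.

(c)$\Rightarrow$(d) The element $\theta^N$ is unipotent and diagonalisable, so it equals $1$. Hence $\rho_0(t^N)=T^N=\id$. The kernel of $\pi$ is then a normal subgroup of $\SL_2(\CC)$ which contains $t^N$. It is thus the whole group.

(d)$\Rightarrow$(a) By assumption, $\rho_0$ is trivial on $\cU/\cN$. So $\tom(\rho_0(\gamma)^{-1}e)=1$ for all $\omega\in\Omega$ and $\gamma\in\Gamma(N)$. By \ref{rankone},
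$$x_{\gamma\lambda}(e)=x\qquad\text{for all }x\in\cH,\ \gamma\in\Gamma(N).$$

Let $p\equiv1\pmod N$ be a prime. Then $(p,N)=\gamma\lambda$ for some $\gamma\in\Gamma(N)$. For a projective object $P$, formula \ref{rotation} with $Y=\one$ now gives
$$[P:L]=\Tr\big(\beta^N\,|\,\Hom(P_L,P^{\ot p})\big).$$
The eigenvalues of $\beta^N$ are $p$-th roots of unity. Hence the right side is congruent to $\dim\Hom(P_L,P^{\ot p})=[P^{\ot p}:L]$ modulo $1-\zeta_p$. Both numbers are rational integers, so they are congruent modulo $p$.

Let $I\subseteq\Gr(\cC)$ be the subgroup generated by the classes of projective objects. Since $\Gr(\cC)$ is commutative, we have shown that
$$x^p\equiv x\pmod{p\,\Gr(\cC)}\qquad\text{for all }x\in I.$$
This holds for infinitely many $p$, so $I$ contains no non-zero nilpotent element. The nilradical of $\Gr(\cC)\ot\CC$ is defined over $\QQ$. Therefore $\cH\simeq I\ot\CC$ contains no non-zero nilpotent element either.

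Choose $0\neq x\in\cH^{\omega_\one}$. By (\ref{eigen}), $x^2=\tom_\one(x)x$, and so $\tom_\one(x)\neq0$. Hence some projective object $P$ has non-zero categorical dimension. Then $\one$ is a direct summand of the projective object $P^*\ot P$. Thus $\one$ is projective, and $\cC$ is semisimple.
\end{proof}

\begin{thm}\label{voa}{\bf Vertex operator algebras.} \em
Consider an $\mathbb N$-graded, simple, self-contragredient and $C_2$-cofinite vertex operator algebra whose tensor category of grading-restricted generalised modules is rigid. By a theorem of McRae \cite{McR}, this category is modular, and its twist is $e^{2\pi iL_0}$. So \ref{log} yields:
\smallskip

{\em If $L_0$ acts semisimply on every module, then the module category is semisimple.}
\end{thm}

Finally we use \ref{poly} at $m=0$. This is the one value of $m$ for which the curve operator is not given by a rotation.

\begin{proposition}\label{cyclo}
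If $\cC$ is modular, every ring homomorphism $\Gr(\cC)\to\CC$ takes its values in $\ZZ[\zeta_N]$.
\end{proposition}

\begin{proof}
The homomorphism extends to a character of the finite dimensional commutative algebra $V$. So it has the form $[X]\mapsto\tom_L(\ch_X)$ for some $L$. By (\ref{diagonal}) and (\ref{basic}), $\tom_L(\ch_X)$ is a diagonal entry of the matrix of $(\ch_X)_{(0,1)}$ on $\cR$. It lies in $\QQ(\zeta_N)$ by \ref{poly}(2). It is an algebraic integer because $\Gr(\cC)$ is finite over $\ZZ$.
\end{proof}

\begin{thm}\label{FP}{\bf Frobenius-Perron dimensions.}
Let $\cD$ be any finite tensor category over $\CC$.
\begin{zlist}
\item The Frobenius-Perron dimension of every object of $\cD$ is a cyclotomic integer.
\item If $\cD$ is braided, all values of all ring homomorphisms $\Gr(\cD)\to\CC$ are cyclotomic integers.
\end{zlist}
\end{thm}

\begin{proof}
The Drinfeld centre $\cB=\cZ(\cD)$ is a unimodular braided finite tensor category \cite{ENO2}. It need not have a ribbon structure, so we first pass to its ribbon extension in the sense of Reshetikhin and Turaev \cite{RT}.

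Write $c$ for the braiding of $\cB$. Let $\kappa$ be the canonical automorphism of $\id_\cB$ which any ribbon twist must square to. For modules over a quasitriangular Hopf algebra with Drinfeld element $u$, it is the action of $(uS(u))^{-1}$. It satisfies $\kappa_{X\ot Y}=(\kappa_X\ot\kappa_Y)(c_{Y,X}c_{X,Y})^2$. Let $\cB'$ be the category of pairs $(X,\vartheta)$ with $\vartheta\in\End(X)$ and $\vartheta^2=\kappa_X$. It is a ribbon category with twist $\vartheta$ and tensor product
$$(X,\vartheta)\ot(Y,\vartheta')=\big(X\ot Y,\,(\vartheta\ot\vartheta')\,c_{Y,X}c_{X,Y}\big).$$

In the finite dimensional commutative algebra $\End(\id_\cB)$, the unit $\kappa$ has a square root $r$ with $r_\one=1$. Decomposing under the involution $\vartheta r_X^{-1}$ shows that $\cB'\simeq\cB\oplus\cB$ as an abelian category. Hence $\cB'$ is finite and unimodular, and the forgetful functor $\cB'\to\cB$ is essentially surjective.

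A unimodular ribbon finite tensor category is spherical (\cite[Section 8.10]{EGNO}, \cite{ShSh}), and the centre of a spherical finite tensor category is modular \cite{Sh3}. Thus $\cC=\cZ(\cB')$ is modular. Since $\cB'$ is braided, the functor $\cC\to\cB'$ is essentially surjective. So $\Gr(\cC)\to\Gr(\cB)$ is onto. By \ref{cyclo}, all ring homomorphisms $\Gr(\cB)\to\CC$ take their values in one field $\QQ(\zeta_N)$.

(2) If $\cD$ is braided, then $\Gr(\cB)\to\Gr(\cD)$ is onto, and the assertion follows.

(1) Every object of $\cD$ is a subquotient of an object coming from $\cB$ \cite[Section 7.13]{EGNO}. Choose $X\in\cB$ whose underlying object $F(X)$ has every simple object of $\cD$ as a composition factor. Multiplication by $[F(X)]$ on $\Gr(\cD)$ is then given by a matrix of strictly positive integers.

The Perron eigenvalue of this matrix is simple. It equals $\FP F(X)=\FP X$, which lies in $\QQ(\zeta_N)$. The linear form $\FP$ on $\Gr(\cD)$ is a left eigenvector for this eigenvalue, normalised by $\FP(\one)=1$. It is therefore the unique solution of a system of linear equations over $\QQ(\zeta_N)$. Its values lie in that field, and they are algebraic integers.
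\end{proof}

\end{document}
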